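\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Bs}{\boldsymbol{\sigma}}
\newcommand{\BE}{\mathbf{E}}
\newcommand{\BI}{\mathbf{I}}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\BU}{\mathbf{U}}
\newcommand{\Be}{\mathbf{e}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The possible conductivities of planar composites of two anisotropic crystals in prescribed proportions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the effective conductivity tensors of two-dimensional composites of two anisotropic crystals, when the volume fractions are prescribed and the orientation of each crystal may vary from point to point. This $G$-closure problem was solved in the 1980s for isotropic phases, and for anisotropic phases with free volume fractions. Later work, using translations and quasiconformal mappings, gave bounds that are optimal under additional assumptions. Our answer holds for every pair of crystals and every volume fraction, and it includes the anisotropic effective tensors. The $G$-closure is cut out by the Wiener bounds, a family of trace bounds, an explicit family that we call coating bounds, and the duals of these. The coating bounds are proved by applying the recently established quasiconvexity of the Burkholder--\v{S}ver\'ak function to the pair of potentials and to the inverse mapping. Every tensor within the bounds is attained by hierarchical laminates. The extremal ones are simple laminates in which the crystals lie obliquely to the layers, and infinite rank laminates grown around one particular isotropic simple laminate.
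\end{abstract}

\section{Introduction}

Suppose that two conducting crystals are mixed in the plane in proportions $f$ and $1-f$, with no restriction on the shapes or orientations of the grains. The closure $G_f$ of the set of resulting effective tensors is called the $G$-closure at fixed volume fraction, and finding it is often called the two-polycrystal problem. It is the set over which one optimizes in the relaxed form of a design problem with two anisotropic materials in limited supply. Our purpose is to find $G_f$ for arbitrary crystals.

When both phases are isotropic, the isotropic tensors in $G_f$ were found by Hashin and Shtrikman \cite{HS}, and the whole set by Lurie and Cherkaev \cite{LC1} and by Murat and Tartar \cite{MT,Tartar}. When the phases are anisotropic but the volume fraction is free, the planar $G$-closure is also known \cite{LC2,FMu,FMi}. Grabovsky \cite{Grabovsky} treated two well-ordered anisotropic phases in prescribed proportions with their orientations held fixed.

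The combination of free orientations with a volume constraint has proved harder. Nesi obtained bounds by the translation method \cite{Nesi93}. He then obtained bounds of a different kind \cite{Nesi96} from the area distortion theorem of Astala \cite{Astala}, as refined by Eremenko and Hamilton \cite{EH}, and proved them optimal under additional assumptions on the parameters. Further bounds and optimal geometries in this direction are due to Astala and Miettinen \cite{AM}, Milton and Nesi \cite{MN}, and Astala and Nesi \cite{AN}. These papers are the closest to ours. We make no claim of priority for the cases they settle, for bounds of trace type, or for the use of radially oriented coatings, which goes back to Schulgasser \cite{Schulgasser}. To our knowledge, however, $G_f$ has not previously been determined for a general pair of crystals.

The answer is conveniently pictured in the plane of the two eigenvalues of the effective tensor. One half of the lower boundary of $G_f$ passes through three points $A$, $B$ and $C$. Point $A$ is the simple laminate in which both crystals have their poorly conducting axis normal to the layers. Point $B$ is obtained from it by turning the crystal of larger determinant through $90^\circ$. Point $C$ is the isotropic composite of least conductivity. The arc $AB$ is attained by simple laminates in which both crystals are turned, generally through different angles. The arc $BC$ is attained by infinite rank laminates. These start from the laminate of type $B$ at the special volume fraction $f_0$ which makes it isotropic, and add layers of one crystal or the other according to whether $f>f_0$ or $f<f_0$. The rest of the boundary follows by symmetry and duality.

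The main step is to prove bounds that are sharp along $BC$. For this we use the theorem of Agazzi et al.\ \cite{Agazzi} that a certain function of Burkholder and \v{S}ver\'ak is quasiconvex. Superposing rescaled copies of that function, as in Baernstein and Montgomery-Smith \cite{BM}, and passing to inverse mappings, as in \cite{AIPS}, are known devices. Here the weight in the superposition is dictated by the two crystals, and it is cut off at the field strength found in the isotropic laminate. The laminates along $AB$ are found by writing down the fields that give equality in the bounds and then making them compatible. This technique is described in \cite[Chapter 25]{MiltonBook} and was applied to polycrystals in \cite{NM,Milton20}.

The result is stated in Section 3. The coating bounds are proved in Section 4, the two arcs are constructed in Sections 5 and 6, and the proof is completed in Section 7. We do not treat three or more crystals.

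\section{Preliminaries}

Crystal $j$, for $j=1,2$, has principal conductivities $0<\alpha_j\leq\beta_j$. We put $d_j=\sqrt{\alpha_j\beta_j}$ and label the crystals so that $d_1\leq d_2$. A composite is a measurable field, periodic on the unit square, of the form
\begin{equation}
\Bs(\Bx)=\BR(\Bx)\big[\chi(\Bx)\diag(\alpha_1,\beta_1)+(1-\chi(\Bx))\diag(\alpha_2,\beta_2)\big]\BR(\Bx)^T,
\end{equation}
where $\BR(\Bx)$ is a rotation and $\chi$ is the indicator function of crystal 1. Angular brackets denote the average over a period cell, and $f=\av{\chi}$. We write $\chi_1=1$ and $\chi_2=0$ for the values of $\chi$ in the two crystals.

A pair of potentials $\BU=(U_1,U_2)$ has the matrix valued field $\BE=\nabla\BU$, with entries $E_{ik}=\partial_iU_k$. For each matrix $\BE_0$ there is a unique periodic, square integrable field of this kind with
\begin{equation}\label{cell}
\nabla\cdot(\Bs\BE)=0,\qquad \av{\BE}=\BE_0,
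\end{equation}
and the effective tensor $\Bs_*$ satisfies
\begin{equation}\label{eff}
\av{\Bs\BE}=\Bs_*\BE_0,\qquad \av{\Tr(\BE^T\Bs\BE)}=\Tr(\BE_0^T\Bs_*\BE_0).
\end{equation}
The set $G_f$ is the closure of the set of all such $\Bs_*$ with $\av{\chi}=f$.

We use the following standard facts of homogenization theory \cite{Allaire,MiltonBook}. The set $\CG=\{(f,\Bs_*):\Bs_*\in G_f\}$ is compact, invariant under rotations, and stable under lamination. So we may identify $G_f$ with a set of eigenvalue pairs $(\lambda_1,\lambda_2)$, symmetric under exchange of the coordinates. When diagonal tensors are laminated along a coordinate axis, the conductivities normal to the layers are averaged harmonically and the tangential ones arithmetically. In particular,
\begin{equation}\label{segment}
(\lambda,\mu),\ (\lambda,\mu')\in G_f\quad\Longrightarrow\quad\text{the segment joining them lies in }G_f.
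\end{equation}
Finally there is the duality of Keller, Dykhne and Mendelson \cite[Chapter 3]{MiltonBook}: if $\Bs$ is replaced by $\Bs/\det\Bs$, then $\Bs_*$ is replaced by $\Bs_*/\det\Bs_*$. We call
\begin{equation}\label{dual}
(\hat\alpha_1,\hat\beta_1)=(1/\beta_2,1/\alpha_2),\qquad(\hat\alpha_2,\hat\beta_2)=(1/\beta_1,1/\alpha_1),\qquad\hat f=1-f
\end{equation}
the dual data, and put a hat on anything computed from them. The labels have been exchanged so that $\hat d_1\leq\hat d_2$. Thus $(\lambda_1,\lambda_2)\in G_f$ if and only if $(1/\lambda_1,1/\lambda_2)$ lies in the $G$-closure for the dual data.

For a $2\times2$ matrix $\BE$, let $p\geq|q|$ be its singular values, with the sign of $q$ chosen so that $pq=\det\BE$. Then
\begin{equation}\label{convex}
p+q=\sqrt{(E_{11}+E_{22})^2+(E_{12}-E_{21})^2}
\end{equation}
is a convex function of $\BE$. If $\Bs$ has eigenvalues $\alpha\leq\beta$, then
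\begin{equation}\label{align}
\Tr(\BE^T\Bs\BE)\geq\alpha p^2+\beta q^2.
\end{equation}
The cofactor matrix $\cof\BE=\partial(\det\BE)/\partial\BE$ is linear in $\BE$. For a periodic gradient field it is divergence free, and $\av{\det\BE}=\det\av{\BE}$.

The one deep result that we quote is Theorem 1 of \cite{Agazzi}. It says that the function $L(\BE)$, equal to $pq$ when $p\leq1$ and to $p+q-1$ when $p>1$, is quasiconvex: $\av{L(\BE)}\geq L(\av{\BE})$ for every smooth periodic gradient field. As always with quasiconvexity, the choice of period lattice is immaterial. Writing $z_+=\max\{z,0\}$, we have $L=pq+(p-1)_+(1-q)$. After rescaling, the theorem therefore reads
\begin{equation}\label{BS}
\av{(p-\tau)_+(\tau-q)}\geq(p_0-\tau)_+(\tau-q_0)\qquad\text{for all }\tau>0,
\end{equation}
where $p_0$ and $q_0$ are the signed singular values of $\av{\BE}$.

\section{The bounds and the description of the $G$-closure}

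From now on $0<f<1$. We assume $d_1<d_2$, leaving the elementary case $d_1=d_2$ to the end of Section 7. The Wiener bounds say that both eigenvalues of $\Bs_*$ lie between
\begin{equation}
h=\left(\frac{f}{\alpha_1}+\frac{1-f}{\alpha_2}\right)^{-1}\qquad\text{and}\qquad a=f\beta_1+(1-f)\beta_2.
\end{equation}
The point $A=(h,a)$ is attained by the simple laminate with $\alpha_1$ and $\alpha_2$ normal to the layers.

Point $B$ is the simple laminate with $\alpha_1$ and $\beta_2$ normal to the layers. Its normal and tangential conductivities are
\begin{equation}\label{B}
\lambda_n=\left(\frac{f}{\alpha_1}+\frac{1-f}{\beta_2}\right)^{-1},\qquad\lambda_t=f\beta_1+(1-f)\alpha_2.
\end{equation}
Hence $\lambda_t/\lambda_n-1=k_1f^2+k_2f(1-f)-k_3(1-f)^2$, where
\begin{equation}
k_1=\frac{\beta_1}{\alpha_1}-1\geq0,\qquad k_2=\frac{\beta_1}{\beta_2}+\frac{\alpha_2}{\alpha_1}-2,\qquad k_3=1-\frac{\alpha_2}{\beta_2}\geq0.
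\end{equation}
So this laminate is isotropic, with conductivity $s_0$, at the volume fraction $f_0$ given by
\begin{equation}\label{f0}
f_0=\frac{2k_3}{2k_3+k_2+\sqrt{k_2^2+4k_1k_3}}\in[0,1],\qquad s_0=f_0\beta_1+(1-f_0)\alpha_2.
\end{equation}
The denominator is positive, since $k_3=0$ implies $k_2\geq d_1/d_2+d_2/d_1-2>0$. Thus $f_0$ and $s_0$ depend continuously on the crystals. The equations $\lambda_t=\lambda_n=s_0$ can be written as
\begin{equation}\label{means}
f_0(\beta_1-s_0)=(1-f_0)(s_0-\alpha_2),\qquad f_0\frac{s_0-\alpha_1}{\alpha_1}=(1-f_0)\frac{\beta_2-s_0}{\beta_2}.
\end{equation}
Subtracting the first from $s_0$ times the second gives
\begin{equation}\label{match}
f_0\frac{s_0^2-d_1^2}{\alpha_1}=(1-f_0)\frac{d_2^2-s_0^2}{\beta_2}.
\end{equation}
If $0<f_0<1$, as is the case when both crystals are anisotropic, this shows that $d_1<s_0<d_2$. If $f_0=0$ then crystal 2 is isotropic and $s_0=d_2$. If $f_0=1$ then crystal 1 is isotropic and $s_0=d_1$.

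For $d_1<s<d_2$ define
\begin{equation}\label{F}
F(s)=\begin{cases}
1-(1-f_0)\left[\dfrac{(s-d_1)(s_0+d_1)}{(s+d_1)(s_0-d_1)}\right]^{\alpha_1/d_1}&\text{if }s\leq s_0,\\[3ex]
f_0\left[\dfrac{(d_2-s)(d_2+s_0)}{(d_2+s)(d_2-s_0)}\right]^{\beta_2/d_2}&\text{if }s\geq s_0.
\end{cases}
\end{equation}
Its derivative is
\begin{equation}\label{ode}
F'=-\frac{2\alpha_1(1-F)}{s^2-d_1^2}\quad(s\leq s_0),\qquad F'=-\frac{2\beta_2F}{d_2^2-s^2}\quad(s\geq s_0).
\end{equation}
When both branches are present these expressions agree at $s_0$, by \eqref{match}. So $F$ is continuously differentiable and decreases strictly from $1$ to $0$. We let $s_f$ be the solution of $F(s_f)=f$.

Let $\CL$ be the set of pairs $(\lambda_1,\lambda_2)$ which satisfy three families of lower bounds. These are the Wiener bounds
\begin{equation}\label{W}
\lambda_1\geq h,\qquad\lambda_2\geq h,
\end{equation}
the coating bounds
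\begin{equation}\label{C}
f\geq F(s)+F'(s)\,\frac{\lambda_1\lambda_2-s^2}{2\lambda_i}\qquad\text{for }i=1,2\text{ and }d_1<s<d_2,
\end{equation}
and the trace bounds
\begin{equation}\label{T}
\frac{\lambda_1+\lambda_2+2t}{\lambda_1\lambda_2-t^2}\leq f\,\frac{\alpha_1+\beta_1+2t}{d_1^2-t^2}+(1-f)\,\frac{\alpha_2+\beta_2+2t}{d_2^2-t^2}\qquad\text{for }|t|<d_1.
\end{equation}
Taking $s=s_f$ in \eqref{C} gives
\begin{equation}\label{det}
\lambda_1\lambda_2\geq s_f^2>d_1^2,
\end{equation}
so the denominator on the left of \eqref{T} is positive. Our result is the following.

\medskip
\noindent\textbf{Theorem.} \emph{For any two crystals with $d_1<d_2$, and any $0<f<1$,}
\begin{equation}\label{main}
G_f=\big\{(\lambda_1,\lambda_2)\in\CL\ :\ (1/\lambda_1,1/\lambda_2)\in\hat\CL\big\},
\end{equation}
\emph{where $\hat\CL$ is the set $\CL$ for the dual data \eqref{dual}. If $d_1=d_2$, then $G_f$ is the arc $\lambda_1\lambda_2=d_1^2$, $h\leq\lambda_1\leq a$. In either case every point of $G_f$ is a limit of effective tensors of finite rank laminates.}
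\medskip

In particular the isotropic effective conductivities fill the interval from $s_f$ to $1/\hat s_{\hat f}$, and $F(s)$ is the least amount of crystal 1 with which an isotropic conductivity $s$ can be reached. As an example, take $(\alpha_1,\beta_1)=(1,4)$, $(\alpha_2,\beta_2)=(4,16)$ and $f=1/2$. Then $f_0=1/5$ and $s_0=4$, and the interval is
\begin{equation}
[\,434/167,\ 1336/217\,]\approx[\,2.599,\ 6.157\,].
\end{equation}
Numerical optimization over $t$ shows that the trace bounds and their duals give only about $[2.580,\,6.202]$.

We recall the derivation of \eqref{T} by the translation method \cite{Tartar,LC1,Nesi93}, since we need its condition for equality. If $\det\Bs>t^2$, then by \eqref{align} the quadratic function
\begin{equation}\label{quad}
\Tr(\BE^T\Bs\BE)-2t\det\BE-2\Tr\BE
\end{equation}
is strictly convex. Its minimizer is determined by
\begin{equation}\label{att}
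\Bs\BE-t\cof\BE=\BI,
\end{equation}
whose solution is $\BE=(\cof\Bs+t\BI)/(\det\Bs-t^2)$. The minimum value is $-\Tr\BE=-\phi_t(\Bs)$, where
\begin{equation}
\phi_t(\Bs)=\frac{\Tr\Bs+2t}{\det\Bs-t^2}.
\end{equation}
Averaging \eqref{quad} over the solution of \eqref{cell}, we get
\begin{equation}
\Tr(\BE_0^T\Bs_*\BE_0)-2t\det\BE_0-2\Tr\BE_0\geq-\av{\phi_t(\Bs)}
\end{equation}
for all $\BE_0$ and all $|t|<d_1$. This forces $\det\Bs_*\geq d_1^2$. Minimizing over $\BE_0$ gives $\phi_t(\Bs_*)\leq\av{\phi_t(\Bs)}$, which is \eqref{T}.

Now suppose that a composite supports a periodic gradient field satisfying \eqref{att} everywhere. Then $\Bs\BE=\BI+t\cof\BE$ is divergence free, so $\BE$ solves \eqref{cell}. Averaging gives $\Bs_*\BE_0-t\cof\BE_0=\BI$, and hence
\begin{equation}\label{equal}
\phi_t(\Bs_*)=\Tr\BE_0=\av{\Tr\BE}=\av{\phi_t(\Bs)}.
\end{equation}
Such a composite therefore attains \eqref{T}.

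Call a point $(\mu_1,\mu_2)$ \emph{extremal} if no point of $\CL$ has both $\lambda_1<\mu_1$ and $\lambda_2<\mu_2$. This property is preserved under limits and under exchange of the coordinates. The right side of \eqref{C} is strictly decreasing in each eigenvalue. The partial derivatives of the left side of \eqref{T} are
\begin{equation}
-\frac{(\lambda_2+t)^2}{(\lambda_1\lambda_2-t^2)^2}\qquad\text{and}\qquad-\frac{(\lambda_1+t)^2}{(\lambda_1\lambda_2-t^2)^2},
\end{equation}
and they cannot both vanish when $\lambda_1\lambda_2>t^2$. So any point of $\CL$ at which one of the bounds \eqref{W}, \eqref{C} or \eqref{T} holds with equality is extremal.

\section{Proof of the coating bounds}

It is enough to prove \eqref{C} for the effective tensor of a periodic composite. We may also assume that $\alpha_1<\beta_1$ and $\alpha_2<\beta_2$. Indeed, for a fixed geometry and a fixed $s$, the quantities $\Bs_*$, $F(s)$ and $F'(s)$ depend continuously on the crystals, so the other cases follow on replacing $\beta_j$ by $\beta_j+\varepsilon$ and letting $\varepsilon\to0$.

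We begin with two inequalities for the solution of \eqref{cell}. Suppose that $\det\BE_0>0$. We claim that $q\geq0$ almost everywhere, and that
\begin{align}
\av{(p-\tau)_+(\tau-q)}&\geq0\qquad\text{if }\tau\geq q_0,\label{K1}\\
\av{(p-\tau)(\tau-q)_+}&\geq0\qquad\text{if }0<\tau\leq p_0.\label{K2}
\end{align}
If $\Bs$ is mollified, the corresponding fields converge to $\BE$ in $L^2$. The integrands are continuous in $\BE$ and grow at most quadratically. So it suffices to prove the claim for smooth, uniformly positive definite $\Bs$. Then \eqref{K1} is immediate from \eqref{BS}.

For smooth $\Bs$ the map $\BU$ is an orientation preserving diffeomorphism of the plane \cite{AlN,BMN}, for the following reason. Each nontrivial linear combination of $U_1$ and $U_2$ is a nonconstant solution of a planar elliptic equation, so the zeros of its gradient are isolated and have negative index \cite{HW}. The indices of a vector field on the torus sum to zero, so there are no zeros. Hence $\det\BE$ never vanishes, and it is positive because its average is. As $\BU$ is a bounded perturbation of an invertible linear map, it is proper, and so it is a diffeomorphism.

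The inverse of $\BU$ has a smooth gradient, periodic on the image lattice, with average $\BE_0^{-1}$. At the point $\BU(\Bx)$ its singular values are $1/q\geq1/p$. We apply \eqref{BS} to it, with $1/\tau\geq1/p_0$ in place of $\tau$, and change variables back to $\Bx$. Since the Jacobian is $pq$, this gives
\begin{equation}
0\leq\left\langle pq\Big(\frac1q-\frac1\tau\Big)_+\Big(\frac1\tau-\frac1p\Big)\right\rangle=\frac{1}{\tau^2}\av{(\tau-q)_+(p-\tau)},
\end{equation}
which is \eqref{K2}.

Next we introduce a family of comparison functions. For $d_1<s<d_2$ let
\begin{equation}\label{Tdef}
\tau(s)=\sqrt{-F'(s)/2},\qquad T_1(s)=\frac{\alpha_1(\beta_1-s)}{s-\alpha_1},\qquad T_2(s)=\frac{\beta_2(s-\alpha_2)}{\beta_2-s}.
\end{equation}
Here $T_1$ is strictly decreasing and $T_2$ is strictly increasing. By \eqref{means} they take a common value $t_0$ at $s_0$. Since $T_1>-\alpha_1$ and $T_1(d_1)=d_1$, we have
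\begin{equation}\label{t0}
-\alpha_1<t_0<d_1.
\end{equation}
Put $T=\max\{T_1,T_2\}$, so that $T=T_1$ for $s\leq s_0$ and $T=T_2$ for $s\geq s_0$. On these two ranges $s-T$ equals $(s^2-d_1^2)/(s-\alpha_1)$ and $(d_2^2-s^2)/(\beta_2-s)$ respectively. Logarithmic differentiation of \eqref{ode} then gives, on both ranges,
\begin{equation}\label{tau}
s-T>0,\qquad\tau'=-\frac{\tau}{s-T}<0,\qquad(s\tau)'=T\tau'.
\end{equation}
Near $d_1$, $\tau^2$ behaves like $(s-d_1)^{\alpha_1/d_1-1}$, and near $d_2$ it behaves like $(d_2-s)^{\beta_2/d_2-1}$. So $\tau$ decreases from $\infty$ to $0$.

With $\tau$ and $T$ evaluated at $s$, define the symmetric function
\begin{equation}\label{ell}
\ell_s(p,q)=F(s)+2s\tau(p+q-\tau)+2T(p-\tau)(q-\tau).
\end{equation}
Up to a constant this is $2\tau(s-T)(p+q)+2Tpq$. By \eqref{convex}, \eqref{tau} and Jensen's inequality,
\begin{equation}\label{jensen}
\av{\ell_s(p,q)}\geq\ell_s(p_0,q_0).
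\end{equation}
When \eqref{ell} is differentiated using $F'=-2\tau^2$ and \eqref{tau}, all the terms cancel except one:
\begin{equation}\label{dell}
\frac{\partial\ell_s}{\partial s}=2T'(s)\,(p-\tau(s))(q-\tau(s))\qquad(s\neq s_0).
\end{equation}

We compare $\ell_s$ with the functions
\begin{equation}
w_j(p,q)=\alpha_jp^2+\beta_jq^2+\chi_j,\qquad j=1,2.
\end{equation}
To do so, set
\begin{equation}
H_1=1-F+\tau^2\,\frac{d_1^2-s^2}{\alpha_1},\qquad H_2=-F+\tau^2\,\frac{d_2^2-s^2}{\beta_2}.
\end{equation}
By \eqref{ode}, $H_1=0$ for $s\leq s_0$ and $H_2=0$ for $s\geq s_0$. By \eqref{tau},
\begin{equation}
H_1'=2\tau\tau'\,\frac{s-\alpha_1}{\alpha_1}\,(T_1-T)\geq0,\qquad H_2'=2\tau\tau'\,\frac{\beta_2-s}{\beta_2}\,(T-T_2)\leq0.
\end{equation}
Hence $H_1\geq0$ and $H_2\geq0$ throughout $(d_1,d_2)$. Now $\ell_s(z,\tau)=\ell_s(\tau,z)=F+2s\tau z$, and so
\begin{equation}
\begin{aligned}
\min_z\,(w_j-\ell_s)(z,\tau)&=\chi_j-F+\tau^2(d_j^2-s^2)/\alpha_j,\\
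\min_z\,(w_j-\ell_s)(\tau,z)&=\chi_j-F+\tau^2(d_j^2-s^2)/\beta_j.
\end{aligned}
\end{equation}
Both are at least $H_j$, because $d_1<s<d_2$ and $\alpha_j<\beta_j$. We conclude that
\begin{equation}\label{lines}
\ell_s\leq\min\{w_1,w_2\}\qquad\text{on the lines }p=\tau(s)\text{ and }q=\tau(s).
\end{equation}

At $s=s_0$ more is true. Write $\tau_0=\tau(s_0)$. The quadratic $w_1-\ell_{s_0}$ and its gradient vanish at $(s_0\tau_0/\alpha_1,\tau_0)$, since $H_1(s_0)=0$ and $T_1(s_0)=t_0$. Likewise $w_2-\ell_{s_0}$ and its gradient vanish at $(\tau_0,s_0\tau_0/\beta_2)$, since $H_2(s_0)=0$ and $T_2(s_0)=t_0$. Both quadratics are convex, because $|t_0|<d_1$ by \eqref{t0}. Therefore
\begin{equation}\label{global}
\ell_{s_0}\leq\min\{w_1,w_2\}\qquad\text{for all }p\text{ and }q.
\end{equation}

Now fix $s$, and abbreviate $\tau(r)$ to $\tau_r$. We correct $\ell_s$ by a superposition of the integrands in \eqref{K1} or \eqref{K2}. If $s\leq s_0$, define
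\begin{equation}\label{g1}
\begin{aligned}
g(p,q)&=\ell_s(p,q)+2\int_s^{s_0}|T'(r)|\,(p-\tau_r)(\tau_r-q)_+\,dr\\
&=\ell_{s_0}(p,q)+2\int_s^{s_0}|T'(r)|\,(p-\tau_r)(q-\tau_r)_+\,dr.
\end{aligned}
\end{equation}
If $s\geq s_0$, define
\begin{equation}\label{g2}
\begin{aligned}
g(p,q)&=\ell_s(p,q)+2\int_{s_0}^s|T'(r)|\,(p-\tau_r)_+(\tau_r-q)\,dr\\
&=\ell_{s_0}(p,q)+2\int_{s_0}^s|T'(r)|\,(\tau_r-p)_+(\tau_r-q)\,dr.
\end{aligned}
\end{equation}
In each case the two expressions agree by \eqref{dell}. We claim that
\begin{equation}\label{minor}
g\leq\min\{w_1,w_2\}\qquad\text{for }p\geq q\geq0.
\end{equation}
By continuity we may take $q>0$. Use the second expression for $g$, whose integrand is nonnegative since $p\geq q$. In \eqref{g1} the integral vanishes if $q\leq\tau_0$, and then \eqref{global} applies. If $q>\tau_0$, choose $s'<s_0$ with $\tau(s')=q$. The integrand vanishes for $r<s'$, so the integral is at most the integral over $(s',s_0)$. By \eqref{dell} this says that $g(p,q)\leq\ell_{s'}(p,q)$, and \eqref{lines} applies. In \eqref{g2} the integral vanishes if $p\geq\tau_0$. If $p<\tau_0$, choose $s'>s_0$ with $\tau(s')=p$. The integrand vanishes for $r>s'$, so again $g(p,q)\leq\ell_{s'}(p,q)$ and \eqref{lines} applies. This proves \eqref{minor}.

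Finally, let $\lambda_i$ be either eigenvalue of $\Bs_*$ and $\lambda_k$ the other, and put $\tau=\tau(s)$. Take $\BE_0$ symmetric, with the same eigenvectors as $\Bs_*$, and with eigenvalue $X=s\tau/\lambda_i$ corresponding to $\lambda_i$ and eigenvalue $\tau$ corresponding to $\lambda_k$. Then $0<q_0\leq\tau\leq p_0$. In \eqref{g1} we have $\tau_r\leq\tau\leq p_0$, and in \eqref{g2} we have $\tau_r\geq\tau\geq q_0$. So \eqref{K2} or \eqref{K1}, applied to the first expression for $g$, gives $\av{g}\geq\av{\ell_s}$. Together with \eqref{eff}, \eqref{align}, \eqref{minor} and \eqref{jensen}, this yields
\begin{equation}
\lambda_iX^2+\lambda_k\tau^2+f=\av{\Tr(\BE^T\Bs\BE)+\chi}\geq\av{g}\geq\ell_s(X,\tau)=F(s)+2s\tau X.
\end{equation}
Thus $f\geq F(s)-\tau^2(\lambda_k-s^2/\lambda_i)$. Since $\tau^2=-F'(s)/2$, this is \eqref{C}.

We have now shown that $G_f\subset\CL$. By duality, $G_f$ is contained in the right side of \eqref{main}.

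\section{Simple laminates that attain the trace bounds (the arc $AB$)}

In this section we join $A$ to $B$ by a continuous path of extremal points of $G_f$. Here and in the next section we list the eigenvalues of a composite in increasing order when regarding it as a point of a path.

Suppose first that both crystals are anisotropic, and let $-d_1<t\leq t_0$. According to \eqref{att}, the field in crystal $j$ should be a symmetric matrix with eigenvalues
\begin{equation}\label{pq}
p_j=\frac{\beta_j+t}{d_j^2-t^2}>q_j=\frac{\alpha_j+t}{d_j^2-t^2}
\end{equation}
along the axes of conductivity $\alpha_j$ and $\beta_j$ respectively. We look for two such matrices that are compatible across layers with normal $\Be_1$. Put
\begin{equation}
\Delta=p_1+q_1-p_2-q_2,\qquad P=(p_1-p_2)(q_1-q_2)(p_1-q_2)(q_1-p_2),
\end{equation}
and suppose that $P\leq0$ and $\Delta\neq0$. Define
\begin{equation}\label{Ej}
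\BE_j=\begin{pmatrix}p_j+q_j-\kappa&\gamma\\\gamma&\kappa\end{pmatrix},\qquad\kappa=\frac{p_1q_1-p_2q_2}{\Delta},\qquad\gamma=\frac{\sqrt{-P}}{|\Delta|}.
\end{equation}
The polynomials $\pi_j(z)=(z-p_j)(z-q_j)$ satisfy $\pi_2(z)-\pi_1(z)=\Delta\cdot(z-\kappa)$. Hence
\begin{equation}
P=\pi_2(p_1)\pi_2(q_1)=\Delta^2\pi_1(\kappa)=\Delta^2\pi_2(\kappa).
\end{equation}
So $\gamma^2=-\pi_j(\kappa)$, which means that $\BE_j$ has eigenvalues $p_j$ and $q_j$. The tensor
\begin{equation}\label{sj}
\Bs_j=(d_j^2-t^2)\cof\BE_j-t\BI
\end{equation}
then has eigenvalues $\alpha_j$ and $\beta_j$, and $\Bs_j$ and $\BE_j$ satisfy \eqref{att}. Moreover $\BE_1-\BE_2=\Delta\,\Be_1\otimes\Be_1$. By \eqref{equal}, the simple laminate of $\Bs_1$ and $\Bs_2$ with normal $\Be_1$, in proportions $f$ and $1-f$, attains \eqref{T}. It depends continuously on $t$ as long as $P\leq0$ and $\Delta\neq0$.

If $\BE_1$ and $\BE_2$ have an eigenvalue in common, then it equals $\kappa$, and $\gamma=0$. The crystals are then aligned with the layers. When $q_1=q_2$ the laminate is $A$. When $q_1=p_2$ it is $B$. When $p_1=p_2$ it is the laminate with $\beta_1$ and $\beta_2$ normal to the layers, which we call $A'$.

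It remains to follow the signs of the four factors of $P$ on $(-d_1,t_0]$. First,
\begin{equation}
p_1\geq\frac1{d_1-t}>\frac1{d_2-t}\geq q_2.
\end{equation}
Second, $q_1\leq0<p_2$ if $t\leq-\alpha_1$, while for $t>-\alpha_1$,
\begin{equation}
\frac1{q_1}+t=\frac{\alpha_1(\beta_1+t)}{\alpha_1+t},\qquad\frac1{p_2}+t=\frac{\beta_2(\alpha_2+t)}{\beta_2+t}.
\end{equation}
These are the inverses of the fractional linear maps $T_1$ and $T_2$. The first decreases, the second increases, and both equal $s_0$ at $t_0$. So $q_1<p_2$ for $t<t_0$, and $q_1=p_2$ at $t_0$. Consequently $P\leq0$ whenever
\begin{equation}\label{sign}
(p_1-p_2)(q_1-q_2)\geq0.
\end{equation}

After multiplication by $(d_1^2-t^2)(d_2^2-t^2)$, each factor in \eqref{sign} becomes a polynomial in $t$ of degree at most two. Both factors are positive at $t_0$, where $p_1>q_1=p_2>q_2$. As $t\to-d_1$ we have $p_1\to+\infty$ and $q_1\to-\infty$. Therefore $q_1-q_2$ has exactly one zero $t_A$ in $(-d_1,t_0)$, where it changes from negative to positive. The set where $p_1\leq p_2$ is either empty or an interval $[t_-,t_+]\subset(-d_1,t_0)$, with $p_1=p_2$ at its ends.

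Assume that $\alpha_1\neq\alpha_2$. Since $\alpha_jp_j-tq_j=1$ and $p_j>0$, the two factors in \eqref{sign} never vanish together, and so \eqref{sign} implies $\Delta\neq0$. If the set where $p_1\leq p_2$ is empty, or if $t_+<t_A$, let $t$ run from $t_A$ to $t_0$. Then \eqref{sign} holds throughout, and the laminate moves from $A$ to $B$. Otherwise, let $t$ run from $t_A$ to $t_-$, and afterwards from $t_+$ to $t_0$. On the first stage both factors in \eqref{sign} are nonnegative if $t_A<t_-$, and both are nonpositive if $t_A>t_-$. On the second stage both are nonnegative. The laminate moves from $A$ to $A'$ and then from $A'$ to $B$.

If $\alpha_1=\alpha_2=\alpha$, then $t_A=-\alpha$ and $p_1-p_2=t(q_1-q_2)/\alpha$. It follows that $t_0>0$, and as $t$ runs from $0$ to $t_0$ the laminate moves from $A'$ to $B$, with $\Delta>0$. Both $A$ and $A'$ have smaller eigenvalue $h=\alpha$. The segment joining them lies in $G_f$ by \eqref{segment}, and it attains \eqref{W}.

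There remain the cases in which a crystal is isotropic. If $\alpha_2=\beta_2$, then $A=B$ and there is nothing to prove. If $\alpha_1=\beta_1=d_1$, then $\phi_t(d_1\BI)=2/(d_1-t)$. In view of \eqref{det}, the bound \eqref{T} extends to $t=-d_1$ for all points of $\CL$, and equality there still implies extremality. At this value of $t$, the condition \eqref{att} in crystal 1 says only that $\Tr\BE=1/d_1$. Give crystal 2 any orientation and let $\BE_2$ solve \eqref{att} in it. Take $\BE_1=\BE_2+c\,\Be_1\otimes\Be_1$, with $c$ chosen so that $\Tr\BE_1=1/d_1$. By the argument leading to \eqref{equal}, every simple laminate is extremal. Turning crystal 2 through $90^\circ$ carries $A$ to $B$.

\section{Infinite rank laminates that attain the coating bounds (the arc $BC$)}

We now continue the path from $B$ to the isotropic point $C=(s_f,s_f)$. If $f=f_0$ these points coincide. Otherwise we select one crystal $j$ as the coating, and orient it to have conductivity $b_n$ normal to the layers and $b_t$ along them:
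\begin{equation}
(j,b_n,b_t)=(1,\alpha_1,\beta_1)\quad\text{if }f>f_0,\qquad(j,b_n,b_t)=(2,\beta_2,\alpha_2)\quad\text{if }f<f_0.
\end{equation}
In both cases $s_f$ lies strictly between $s_0$ and $d_j$, and between those two values \eqref{ode} takes the form
\begin{equation}\label{ode2}
2(\chi_j-F)=F'(s)\,(b_t-s^2/b_n).
\end{equation}

Take a composite with tensor $\diag(\mu_1,\mu_2)$ and volume fraction $\theta$ of crystal 1. Laminate it, with normal $\Be_1$, with a proportion $\varepsilon$ of the coating. Then laminate the result, with normal $\Be_2$, with a proportion $\varepsilon$ of the coating turned through $90^\circ$. The combined effect is
\begin{equation}
\mu_i\mapsto\mu_i+\varepsilon(b_t-\mu_i^2/b_n)+O(\varepsilon^2),\qquad\theta\mapsto\theta+2\varepsilon(\chi_j-\theta)+O(\varepsilon^2),
\end{equation}
with errors that are uniform on $\CG$. Start from the isotropic simple laminate with $\theta=f_0$ and $\mu_1=\mu_2=s_0$, and repeat this step $N$ times with $\varepsilon=\rho/N$. By the convergence of Euler's method, as $N\to\infty$ the result tends to $(\theta(\rho),s(\rho)\BI)$, where
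\begin{equation}
\frac{ds}{d\rho}=b_t-\frac{s^2}{b_n},\qquad\frac{d\theta}{d\rho}=2(\chi_j-\theta),\qquad s(0)=s_0,\quad\theta(0)=f_0.
\end{equation}
As $\rho$ increases, $s$ moves monotonically from $s_0$ and tends to $d_j$. Comparison with \eqref{ode2} shows that $\theta=F(s)$. Since $\CG$ is closed,
\begin{equation}\label{iso}
(F(s),s\BI)\in\CG\qquad\text{for all }s\text{ between }s_0\text{ and }s_f,
\end{equation}
where $F(s_0)=f_0$ also when $s_0$ is an endpoint of $(d_1,d_2)$. This is the laminate version of an assemblage of disks with radially oriented coatings, the cores being made of the isotropic simple laminate.

To reach the volume fraction $f$, laminate the material \eqref{iso} once more with the coating, in proportions $\nu$ and $1-\nu$, where
\begin{equation}
\nu=\frac{\chi_j-f}{\chi_j-F(s)}\in(0,1].
\end{equation}
The result lies in $G_f$ and has eigenvalues
\begin{equation}\label{BC}
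\lambda_n=\left(\frac\nu s+\frac{1-\nu}{b_n}\right)^{-1},\qquad\lambda_t=\nu s+(1-\nu)b_t.
\end{equation}
For $s\neq s_0$ we find from \eqref{ode2} that
\begin{equation}
F'(s)\,\frac{\lambda_n\lambda_t-s^2}{2\lambda_n}=\frac{F'(s)}2(1-\nu)\Big(b_t-\frac{s^2}{b_n}\Big)=(1-\nu)(\chi_j-F(s))=f-F(s).
\end{equation}
So \eqref{C} holds with equality and the point \eqref{BC} is extremal. At $s=s_f$ we have $\nu=1$, and the point is $C$. At $s=s_0$ we are adding parallel layers of the coating to the laminate \eqref{B} of volume fraction $f_0$, and the point is $B$.

\section{Proof that every tensor within the bounds is attained}

The arcs $AB$ and $BC$, followed by their reflections in the diagonal, form a continuous path of extremal points of $G_f$ from $(h,a)$ to $(a,h)$. The first coordinate takes every value in $[h,a]$ along this path.

Let $(\lambda_1,\lambda_2)$ belong to the right side of \eqref{main}. Since $\hat h=1/a$, the bounds \eqref{W} and their duals give $h\leq\lambda_i\leq a$. We claim that there is a $\mu$ with
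\begin{equation}\label{below}
(\lambda_1,\mu)\in G_f,\qquad\mu\leq\lambda_2.
\end{equation}
If $\lambda_1=a$, take $\mu=h$. If $\lambda_1<a$, then for each small $\varepsilon>0$ the path contains a point $(\lambda_1+\varepsilon,\mu_\varepsilon)$. This point is extremal and $(\lambda_1,\lambda_2)\in\CL$, so $\mu_\varepsilon\leq\lambda_2$. Letting $\varepsilon\to0$ along a subsequence gives \eqref{below}.

The same argument applies to the dual data and the point $(1/\lambda_1,1/\lambda_2)$. By duality it gives $(\lambda_1,\mu')\in G_f$ with $\mu'\geq\lambda_2$. Now \eqref{segment} shows that $(\lambda_1,\lambda_2)\in G_f$. This proves \eqref{main}.

Lastly, suppose that $d_1=d_2=d$. Then $\Bs/\det\Bs=\Bs/d^2$, so duality gives $\det\Bs_*=d^2$. The Wiener bounds confine $G_f$ to the arc of the hyperbola $\lambda_1\lambda_2=d^2$ between $(h,a)$ and $(a,h)$. Laminating $\diag(h,a)$ with $\diag(a,h)$ in varying proportions gives a continuous path in $G_f$ from one end of this arc to the other, so the whole arc is attained.

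In all cases we have used only rotations, laminations and limits, starting from the two crystals. Hence $G_f$ coincides with the lamination closure at volume fraction $f$, and the theorem is proved.

\end{document}
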